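\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\pf}{\noindent{\bf Proof.} }
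\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\title{A direct image theorem for exponentially twisted cyclic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Gauss-Manin system of a proper map from a smooth variety is regular holonomic, and by Saito's theory its Hodge filtration is strict and Cohen-Macaulay. We prove the same for every differential graded algebra which is smooth over a field of characteristic zero and proper over an affine space. The algebra need not come from geometry and nothing is assumed about its fibers. Over a point this is Kaledin's degeneration theorem.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex quasi-projective variety and $f=(f_1,\ldots,f_m):X\to\mathbb{A}^m$ a proper map. The Gauss-Manin system of $f$ and its Hodge filtration are both recorded by
\begin{equation}\label{geom}
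\mathbb{H}^*\Big(\Omega_X^*[u,\xi_1,\ldots,\xi_m],\ ud-\sum\xi_i\,df_i\Big).
\end{equation}
This module has three fundamental properties:
\begin{enumerate}
\item[i)] it has no $u$-torsion (strictness of the Hodge filtration);
\item[ii)] at $u=0$ it is a Cohen-Macaulay sheaf on $T^*\mathbb{A}^m$ with Lagrangian support;
\item[iii)] at $u=1$ it is a regular holonomic $\cD$-module with quasi-unipotent local monodromy.
\end{enumerate}
The last one is classical, and the first two come from Saito's direct image theorem \cite{Sai}. For $m=0$ they amount to the degeneration of the Hodge-to-de Rham spectral sequence. For $m=1$ they give the theorem of Barannikov and Kontsevich, see \cite{Sab}.

Shklyarov \cite{Shk} attached a $\cD$-module $\HP_*(A,t)$, the exponentially twisted cyclic homology, to any dg algebra or dg category $A$ over $\K[t]=\K[t_1,\ldots,t_m]$. He showed that for perfect complexes on $X$ it is the Fourier transform of the Gauss-Manin system. The counterpart of (\ref{geom}) in his construction is
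\begin{equation}\label{nc}
\cM(A)=\rH^*\Big(\rC(A)[[u,\xi]],\ b+uB+\sum\xi_i\beta_i\Big),
\end{equation}
where $\rC(A)$ is the Hochschild complex over $\K$ and $\beta_i$ plays the role of $-df_i$. The hypotheses on $(X,f)$ also make sense for $A$: it should be smooth over $\K$, and $\rH^*(A)$ should be finitely generated over $\K[t]$. From the point of view of non-commutative Hodge theory \cite{KKP}, one wants to know whether these two conditions alone imply i)--iii).

We prove that they do (Theorem \ref{main}). {\it For every such $A$ over a field of characteristic zero, the module $\cM(A)$ has the properties {\rm i), ii)} and {\rm iii)}. Moreover, $\K[t]$-linear functors induce morphisms which are strict for the Hodge filtrations.} Among the consequences are a non-commutative Barannikov-Kontsevich theorem and the finite dimensionality of the ordinary periodic cyclic homology of $A$ (Corollary \ref{cor}). In the geometric case we obtain a proof of i) and ii) which uses neither analysis nor Hodge modules.

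The case $m=0$ is due to Kaledin \cite{Ka1}, and Mathew \cite{Ma} reproved it using topological Hochschild homology. The closest relative result is that of Petrov, Vaintrob and Vologodsky \cite{PVV}, who prove degeneration, regularity and quasi-unipotence for algebras which are smooth and proper {\it over} a curve. Pomerleano and Seidel \cite{PS1,PS2} treat one-parameter families with singular fibers that arise from Fukaya categories. In \cite{PS1} holonomicity and generic smoothness are supplied by Floer theory. Chen \cite{Ch} proves regularity and quasi-unipotence of the $u$-connection of a smooth and proper $\ZZ/2$-graded category; see also \cite{Re} for related formulas for the $p$-curvature. In our setting the singular fibers are arbitrary, and it is not clear in advance that the $\cD$-module is even holonomic. The usual geometric reductions are unavailable, since smooth dg algebras need not have smooth compactifications \cite{Ef}.

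The proof is by reduction modulo $p$, in the tradition of \cite{DI,Ka1,OV,PVV}. Write $M$ for the $\cD$-module and $N$ for the cohomology of the complex in (\ref{nc}) at $u=0$. We show that for large $p$, on the whole formal neighborhood of the zero section, the $p$-curvature module of $M$ is the sum of $p^m$ copies of the Frobenius twist of $N$ (Theorem \ref{cartier}). This holds to all orders, although the $p$-curvature need not be nilpotent. On the other hand, the multiplicity of a $\cD$-module in characteristic $p$ along a conic component of dimension $d$ is divisible by $p^d$. Comparing the two powers of $p$ gives $d\le m$, and the same comparison then gives strictness.

Several ingredients are borrowed. The use of the cyclotomic Frobenius follows \cite{Ma}, and Proposition \ref{segal} is a topological form of a comparison theorem of Kaledin \cite{Ka2}. The relation between circle actions and filtered $\cD$-modules is that of \cite{BN}. We regard categories over Laurent polynomials as categories with a topological torus action, following Teleman \cite{Te}, whose picture also predicts Lagrangian supports. That Steenrod operations produce the center of the resulting algebra of differential operators was observed by Lonergan \cite{Lo}. The passage from holonomicity to purity of the $p$-support is as in \cite{Bi}.

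Two remarks on the scope of the result are in order. First, any affine base of finite type can be embedded in $\mathbb{A}^m$, so the choice of base is no restriction. Second, the theorem concerns filtered $\cD$-modules only. We do not construct a rational structure or a weight filtration, and we do not claim a decomposition theorem.

\medskip
\noindent{\bf Conventions.} $\K$ is a field of characteristic $0$. Complexes are cohomological and $\pi_n=\rH^{-n}$. Tensor products of algebras, complexes and spectra are derived. Power series in graded variables are understood in the graded sense. The length of a module is denoted by $\ell$, and the cyclic group of order $p$ by $C_p$.

\section{Twisted cyclic homology and torus actions}

\subsection{}\label{defs}
Put $R=\K[t]$. We say that a dg $R$-algebra $A$ satisfies (SP) if
\begin{itemize}
\item[(S)] $A$ is a perfect module over $A^e=A\otimes_\K A^{\rm op}$;
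\item[(P)] $\bigoplus_n\rH^n(A)$ is a finitely generated $R$-module.
\end{itemize}
We use the same term for dg categories Morita equivalent over $R$ to such algebras. We also use it when $R$ is replaced by Laurent polynomials, or $\K$ by a regular ring.

Let $\rC=(\rC(A),b)$ be the normalized Hochschild complex over $\K$ and $B$ the Connes differential. We need three more operators from \cite[Sect. 3.2]{Shk}. The operator $\beta_i$, of degree $-1$, is up to sign the shuffle product with $1[t_i]$. The operator $e_i$ multiplies the zeroth tensor factor by $t_i$. The operator $E_i$, of degree $-2$, is a signed sum of terms which insert $t_i$, rotate the tensor and put $1$ in front. Let $u,\xi_1,\ldots,\xi_m$ have degree $2$ and set
\[
\Tot(\rC)=\Big(\rC[[u,\xi]],\ b+uB+\sum\xi_i\beta_i\Big),\qquad
x_i=e_i+uE_i-u\frac{\partial}{\partial\xi_i}.
\]
By \cite[Prop. 3.2]{Shk}, $\Tot(\rC)$ is a complex and the $x_i$ are chain maps. We have $[\xi_i,x_j]=\delta_{ij}u$, and the $x_i$ commute on cohomology (Proposition \ref{rep}). Thus $\cM=\rH^*(\Tot(\rC))$ is a graded module over the Rees algebra $\cD_u=\K[u]\langle x,\xi\rangle$ of the Weyl algebra. Put
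\[
N=\rH^*(\Tot(\rC)/u),\qquad M=\cM/(u-1)\cM .
\]
Then $N$ is a graded $R[\xi]$-module. The module $M$ is a $\ZZ/2$-graded $\cD_{\mathbb{A}^m}$-module with $\xi_i=\partial/\partial x_i$. Its {\it Hodge filtration} $F_jM$ is the image of $\cM^{2j}\oplus\cM^{2j+1}$. If $\cT\subset\cM$ denotes the $u$-power torsion, there are inclusions
\begin{equation}\label{filt}
\cT/u\cT\ \subset\ \cM/u\cM\ \subset\ N,\qquad (\cM/u\cM)\big/(\cT/u\cT)=\gr M .
\end{equation}

\begin{proposition}\label{fin}
Assume {\rm (SP)}. Then $\rH^*(\rC)$, $N$ and $\cM$ are finitely generated over $R$, $R[\xi]$ and $\cD_u$ respectively. The module $\HP_*(A,t)$ of \cite{Shk} is $M$, with $\tau_i$ acting as $\partial/\partial x_i$ and $\partial/\partial\tau_i$ as $-x_i$.
\end{proposition}

\pf The bimodules $P$ for which $\rH^*(A\otimes_{A^e}P)$ is finitely generated over $R$, acting on the first factor, form a thick subcategory. It contains $A^e$, hence $A$. So $\rH^*(\rC)$ is finitely generated, and in particular bounded. The spectral sequence $\rH^*(\rC)[\xi]\Rightarrow N$ is therefore finite in each degree, and $N$ is finitely generated. So is $\cM$, since it is bounded below and $\cM/u\cM\subset N$.

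The substitution $\xi_i=u\tau_i$ embeds $\Tot(\rC)[u^{-1}]$ in the complex $\rC[\tau](\!(u)\!)$ defining $\HP_*(A,t)$, compatibly with the stated operators. Contract $(\rC,b)$ onto its cohomology and apply homological perturbation to $u(B+\sum\tau_i\beta_i)$. As $\rH^*(\rC)$ is bounded, both complexes retract onto the same complex $\rH^*(\rC)[\tau,u^{\pm1}]$. \epf

\subsection{}
We next describe $\Tot$ without formulas. Let $\cK$ be the $\infty$-category of $S^1$-equivariant modules over $\HH(R)$. It contains $\rC(A)$, and also $R$ with the trivial circle action.

\begin{proposition}\label{rep}
$\Tot$ extends to a functor on $\cK$ isomorphic to $\RHom_\cK(R,-)$. The graded algebra of homotopy classes of its natural endomorphisms is $\cD_u$.
\end{proposition}

\pf Let $R^\natural$ be the cyclic algebra $[n]\mapsto R^{\otimes(n+1)}$. Our operators are built from the cyclic structure maps and the action of $R^\natural$, so they are defined for any complex of cyclic $R^\natural$-modules. The identities between them persist. Indeed, the free cyclic $R^\natural$-modules are summands of the cyclic modules of $R$-linear path categories of cyclic quivers.

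Geometric realization of cyclic objects is a symmetric monoidal localization onto objects with an $S^1$-action. Hence $\cK$ is obtained from complexes of cyclic $R^\natural$-modules by inverting the maps which are quasi-isomorphisms for $b$. By completeness $\Tot$ inverts these maps, so it descends to $\cK$.

The forgetful functor on $\cK$ is corepresented by a free object $P$. The cohomology of $P$ is the algebra of natural operations $\Omega_R^*\langle B\rangle$, in which $\beta_i=\pm dt_i$. This algebra is free over the exterior algebra on $B,\beta_1,\ldots,\beta_m$, with the monomials in $t$ as a basis. Now $\Tot$ is the limit of the functors $\Tot/(u,\xi)^n$, which are finite extensions of shifts of the forgetful functor. So it is corepresented by an object $Q$ with an exhaustive increasing filtration. The spectral sequence of this filtration starts with the Koszul complex
\[
\Big(\Omega_R^*\langle B\rangle[u^{-1},\xi^{-1}],\ uB+\sum\xi_i\beta_i\Big).
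\]
Thus $\rH^*(Q)$ is a copy of $R$ in degree $0$, generated by the image of the generator of $P$. For the constant cyclic module $R$ we have $\Tot(R)=R[u,\xi]$ with zero differential. Its element $1$ classifies a map $Q\to R$ which sends the generator to $1$, and is therefore an isomorphism.

By Yoneda's lemma, evaluation at $1$ identifies the natural endomorphisms with $R[u,\xi]$. It sends $[x_i,x_j]$ to $0$ and $u^a\xi^bx^c$ to $u^a\xi^bt^c$. \epf

\subsection{}\label{torus}
Over Laurent polynomials there is a topological description. Let $T=(S^1)^m=B\ZZ^m$. Identify its free loop group $LT$ with the homotopy equivalent subgroup $T\times\ZZ^m$ of affine loops, and let $G=LT\rtimes S^1$, where $S^1$ rotates the loops. The identity component of $G$ is $T\times S^1$.

For a commutative ring $\Lambda$, the Hochschild complex of $\Lambda[t^{\pm1}]=\Lambda[\ZZ^m]$ over $\Lambda$ is the group algebra $\Lambda[LT]$. Hence the Hochschild complex $\rC_\Lambda$ over $\Lambda$ of a $\Lambda[t^{\pm1}]$-algebra is a complex with an action of $G$. Put
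\[
\cM_\Lambda=\rH^*\big(\rC_\Lambda^{\,h(T\times S^1)}\big),\qquad
N_\Lambda=\rH^*\big(\rC_\Lambda^{\,hT}\big),\qquad
M_\Lambda=\cM_\Lambda/(u-1)\cM_\Lambda .
\]
The ring $\rH^*(B(T\times S^1),\Lambda)=\Lambda[s_1,\ldots,s_m,u]$ and the group $\ZZ^m$ act on $\cM_\Lambda$. Conjugation by $\ZZ^m$ shears $T\times S^1$, so with a suitable sign for $s_j$ we have
\[
s_jt_i=t_i(s_j+\delta_{ij}u).
\]
Thus $M_\Lambda$ is a filtered module over $\cD_\Lambda=\Lambda[t^{\pm1}]\langle s\rangle$, where $s_i=t_i\partial/\partial t_i$, and $N_\Lambda$ is a graded module over $\cO_\Lambda=\Lambda[t^{\pm1},s]$. The inclusions (\ref{filt}) and the finiteness statements of Proposition \ref{fin} hold here for the same reasons as before.

\begin{proposition}\label{compare}
There is a flat line bundle $L$ on ${\rm Spec}\,\K[t^{\pm1}]$, depending only on $m$, with the following property. Let $A$ satisfy {\rm (SP)} and form $\cM_\K$ and $N_\K$ from $A[t^{-1}]$. Then $\cM[x^{-1}]$ is the twist of $\cM_\K$ by $L$, and $N[t^{-1}]\simeq N_\K$ with $s_i=t_i\xi_i$.
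\end{proposition}

\pf On the first page $\rH^*(\rC)[u,\xi]$ of the $(u,\xi)$-adic spectral sequence, $x_i$ acts as $t_i-u\partial/\partial\xi_i$. The second summand is locally nilpotent and commutes with the first. It follows that $\cM(A)[x^{-1}]=\cM(A[t^{-1}])$, and similarly for $N$.

The module $\K[t^{\pm1}]$ is the representation of $G$ induced from the trivial representation of $T\times S^1$. By Proposition \ref{rep}, the restriction of $\Tot$ to representations of $G$ is therefore $(-)^{h(T\times S^1)}$. Computing its natural endomorphisms in the two ways gives a graded isomorphism
\[
\K[s,u]\rtimes\ZZ^m\simeq\cD_u[x^{-1}].
\]
Evaluation at $1$ shows that $t_i\mapsto x_i$. The central element $u$ goes to a nonzero multiple of $u$, and rescaling by the grading we may take the multiple to be $1$. The commutation relations then force $s_j\mapsto x_j\xi_j+ug_j(x)$, where $\sum g_j\,dx_j/x_j$ is closed. This form defines $L$. \epf

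\section{Models over finitely generated rings}

\subsection{}
To\"en's theorem on rings of definition \cite{To} does not apply to our algebras, which are in general neither proper over $\K$ nor smooth over $R$. In this section $R=\K[t^{\pm1}]$. We let $\Lambda$ run over the finitely generated subrings of $\K$ which are smooth over $\ZZ$; their filtered union is $\K$.

\begin{proposition}\label{spread}
An $R$-algebra $A$ satisfying {\rm (SP)} is the base change of a $\Lambda[t^{\pm1}]$-algebra $A_\Lambda$ satisfying {\rm (SP)}, for some $\Lambda$. An $R$-linear functor between the categories of perfect modules over two such algebras also descends to some $\Lambda$.
\end{proposition}

\pf We use the following standard facts \cite{TV,To}. Perfect modules, and likewise homotopically finitely presented algebras, descend along filtered colimits of rings together with their morphisms and homotopies. A homotopically finitely presented algebra is smooth. A module over a smooth algebra which is perfect over the ground ring is perfect.

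\subsubsection{}
We first show that $A$ is homotopically finitely presented over $\K$. Write $A$ as a filtered colimit of finite cell $\K$-algebras $A_j$. By (S), the diagonal bimodule descends to a perfect $(A,A_j)$-bimodule $P_j$. By (P), $P_j$ is also a perfect $(R,A_j)$-bimodule.

The algebra $R=\K[\Omega T]$ is homotopically finitely presented because $T$ is a finite complex. So $R\to A$ factors through some $A_j$. This makes $A_j$ a second perfect $(R,A_j)$-bimodule with base change $A$. The two bimodules are isomorphic for large $j$, and then $P_j$ is free of rank one over $A_j$. The action of $A$ on $P_j$ gives a map $A\to A_j$ whose composition with $A_j\to A$ is an automorphism. Thus $A$ is a retract of $A_j$.

\subsubsection{}
It follows that the $\K$-algebra $A$ descends to a homotopically finitely presented, hence smooth, $\Lambda$-algebra $A_\Lambda$. We enlarge $\Lambda$ whenever necessary. By smoothness the Hochschild cochain complex commutes with base change, so the $t_i$ descend to invertible classes $\theta_i\in\HH^0(A_\Lambda)$. We claim that $\rH^*(A_\Lambda)$ is finitely generated over $\Lambda[\theta^{\pm1}]$.

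The $A\otimes_\K R$-module $A$ consists of a perfect $R$-module and a map from $A$ to its endomorphism algebra. Both descend. We get an $A_\Lambda[t^{\pm1}]$-module $V$ which is perfect over $\Lambda[t^{\pm1}]$, hence over $A_\Lambda[t^{\pm1}]$. Its endomorphisms $t_i-\theta_i$ vanish over $\K$, so we may assume that they vanish.

Consider the composition of the $m$ functors ${\rm Cone}(t_i-\theta_i)$. It takes $A_\Lambda[t^{\pm1}]$ to a free $A_\Lambda$-module of rank one, and its value on $V$ has $V$ as a summand. So $V$ is perfect over $A_\Lambda$. It becomes free of rank one over $A$, so we may assume that $V\simeq A_\Lambda$. The claim follows.

\subsubsection{}
It remains to descend the $R$-linear structure. Such a structure on the category of $A$-modules is an $E_2$-map from $R=\K[\ZZ^m]$ to the Hochschild cochains \cite[Sect. 5.3]{Lu}. Equivalently, it is a pointed map $BT\to Y_\K$, where $Y_\K$ is the double delooping of the space of units of the Hochschild cochains.

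We have $Y_\K={\rm colim}\,Y_\Lambda$. Since $A_\Lambda$ is smooth and bounded, its Hochschild cohomology is bounded. The bound is uniform under enlargement of $\Lambda$, because $\Lambda$ has finite global dimension. So the spaces $Y_\Lambda$ are all $n$-truncated for some $n$, and maps from $BT$ to them are determined by a fixed finite skeleton. Hence the map descends. We may assume that $t_i$ acts as $\theta_i$, and then $A_\Lambda$ satisfies (SP).

Finally, a $\K$-linear functor from perfect $A'$-modules to perfect $A$-modules is a perfect $A$-module $P$ with a map $A'\to{\rm End}(P)$. The space of such functors is therefore the colimit of the corresponding spaces over $\Lambda$. An $R$-linear structure on the functor is a homotopy fixed point of $T$ in the component of $P$. These components are uniformly truncated, since the bimodule $P$ is bounded and both algebras are smooth. So the fixed point descends too. \epf

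\section{Twisted cyclic homology in characteristic $p$}

\subsection{}
Let $k$ be a finite field of odd characteristic $p$ and $W=W(k)$. Let $A_W$ be a $W[t^{\pm1}]$-algebra satisfying (SP), and $A_k$ its reduction. We use the notation of Section \ref{torus}. The algebra $\cD_k$ is Azumaya over its center
\[
Z=k[t_1^{\pm p},\ldots,t_m^{\pm p},\psi_1,\ldots,\psi_m],\qquad \psi_i=s_i-s_i^p .
\]
Here ${\rm Spec}\,Z$ is the Frobenius twist of the cotangent bundle, and $-\psi_i$ is the $p$-curvature along $t_i\partial/\partial t_i$; see \cite{BMR}. Let $\widehat Z$ be the $(\psi)$-adic completion of $Z$. Define a ring isomorphism
\[
\Phi:\cO_k\to Z,\qquad a\mapsto a^p\quad(a\in k),\qquad t_i\mapsto t_i^p,\qquad s_i\mapsto\psi_i .
\]

\begin{theorem}\label{cartier}
Suppose that $N_W$ and $\Ext^1_{\cO_W}(N_W,N_W)$ have no $p$-torsion. Then there is an isomorphism of $\widehat Z$-modules
\[
M_k\otimes_Z\widehat Z\ \simeq\ \big(N_k\otimes_{\cO_k,\Phi}\widehat Z\big)^{\oplus p^m}.
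\]
\end{theorem}

We will compute the source and the target of the cyclotomic Frobenius
\[
\varphi:\THH(A_k)\to\THH(A_k)^{tC_p}
\]
after taking homotopy fixed points of $T$. The following known facts will be used.

\begin{enumerate}
\item[(a)] One has $\pi_*\THH(k)=k[\sigma]$ with $\sigma\in\pi_2$, and $\sigma$ lifts to $\THH(k)^{hS^1}$. The ring $\pi_*\THH(k)^{tC_p}$ maps isomorphically onto the even part of $\pi_*k^{tC_p}=k[u^{\pm1}]\oplus\epsilon k[u^{\pm1}]$, where $\epsilon\in\pi_{-1}$. Moreover $\varphi(a)=a^p$ for $a\in k$, and $\varphi(\sigma)=cu^{-1}$ with $c\in k^\times$. See \cite[Sect. IV.4]{NS} and \cite[Sect. 6]{BMS}.
\item[(b)] The composition $k\to\THH(k)\xrightarrow{\varphi}\THH(k)^{tC_p}\to k^{tC_p}$ is the Tate-valued Frobenius. It acts on mod $p$ cohomology as the total Steenrod power \cite[Thm. IV.1.15, Sect. IV.2]{NS}. In particular, on $\rH^2(BT)$ it is given by
\[
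s_i\ \mapsto\ \prod_{a\in\mathbb{F}_p}(s_i+au)\Big/\prod_{a\ne0}au\ =\ s_i-u^{1-p}s_i^p .
\]
\item[(c)] On $\THH(\Sp[\ZZ^m])=\Sp[LT]$ the Frobenius is induced by the homomorphism $LT\to(LT)^{C_p}=T\times p\ZZ^m$, $(g,n)\mapsto(g,pn)$ \cite[Lem. IV.3.1]{NS}.
\end{enumerate}
By (a), $k$ is equivariantly the cone of $\sigma$ on $\THH(k)$. Hence for any $C_p$-equivariant $\THH(k)$-module $Y$ we have
\begin{equation}\label{double}
\big(Y\otimes_{\THH(k)}k\big)^{tC_p}=Y^{tC_p}\otimes_{\THH(k)^{tC_p}}k^{tC_p}=Y^{tC_p}\oplus\epsilon Y^{tC_p}.
\end{equation}

\subsection{}
We start with the source. This is the only place where the lift to $W$ is used.

\begin{proposition}\label{const}
Under the hypotheses of Theorem \ref{cartier}, there is an isomorphism of graded $\cO_k[\sigma]$-modules $\pi_*\big(\THH(A_k)^{hT}\big)\simeq N_k[[\sigma]]$.
\end{proposition}

\pf Let $\Sp_p$ be the $p$-complete sphere. Regard $W$ as an $\Sp_p[z]$-algebra via $z\mapsto p$, and put
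\[
\BB=\THH(W/\Sp_p[z]),\qquad X=\THH(A_W/\Sp_p[z]).
\]
The groups $\pi_n\BB$ are finitely generated over $W$, and $\BB/z=\THH(k)$. So $\pi_*\BB=W[\sigma]$, as in \cite[Prop. 11.10]{BMS}. The spectrum $X$ is a module over $\BB[LT]$, hence over $W[LT]$, and
\[
X/z=\THH(A_k),\qquad X/\sigma=\rC_W .
\]
By (S), $X$ lies in the thick subcategory of $\BB$-modules generated by $A_W\otimes_W\BB$. So $\pi_nX=0$ for $n\ll0$, and $X=\lim X_j$, where $X_j=X\otimes_\BB\tau_{<2j}\BB=X/\sigma^j$.

We also have $X=\THH(A_W/\Sp_p)\otimes_{\THH(W/\Sp_p)}\BB$ and $\THH(W/\Sp_p)_\QQ=W[1/p]$. This gives an $LT$-equivariant isomorphism
\begin{equation}\label{rat}
X_\QQ\simeq\rC_W\otimes_W\BB_\QQ .
\end{equation}
Put $N_{(j)}=\pi_*(X_j^{hT})$, so that $N_{(1)}=N_W$. As $X_j$ is bounded, its homotopy fixed points commute with rationalization. By (\ref{rat}), the map $N_{(j+1)}\to N_{(j)}$ is a split surjection of $\cO_W$-modules after inverting $p$. The connecting map $N_{(j)}\to N_W$ is therefore rationally zero. Its target has no $p$-torsion, so it is zero, and we get exact sequences
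\[
0\to\sigma^jN_W\to N_{(j+1)}\to N_{(j)}\to0 .
\]

Suppose given a graded $\cO_W$-linear section $N_W\to N_{(j)}$ of the projection. The obstruction to lifting it to $N_{(j+1)}$ lies in $\Ext^1_{\cO_W}(N_W,N_W)$. It vanishes after inverting $p$, hence vanishes. We obtain compatible sections for all $j$, and thus compatible isomorphisms $N_W[\sigma]/\sigma^j\simeq N_{(j)}$. In the limit, $\pi_*(X^{hT})\simeq N_W[[\sigma]]$. This module has no $p$-torsion, and it remains to reduce modulo $z=p$. \epf

\subsection{}
Next we show that $\varphi$ loses no information in large degrees.

\begin{proposition}\label{segal}
Let $A$ be a smooth dg $k$-algebra with bounded cohomology. Then the map $\varphi:\THH(A)\to\THH(A)^{tC_p}$ is an isomorphism on $\pi_n$ for $n\gg0$.
\end{proposition}

\pf For an $A$-bimodule $P$, apply the Tate diagonal termwise to the cyclic bar construction. This gives a map
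\[
\varphi_P:\THH(A;P)\to\THH(A;P^{\otimes_Ap})^{tC_p}
\]
which is natural in the pair $(A,P)$ and equals $\varphi$ for $P=A$; see \cite[Sect. III.2]{NS} and \cite{KMN}. The target is exact in $P$. Indeed, an exact triangle of bimodules filters the $p$-th power, and the mixed terms are induced from the trivial subgroup, as in \cite[Prop. III.1.1]{NS}. Thus the $P$ for which $\varphi_P$ is an isomorphism in large degrees form a thick subcategory. By smoothness it suffices to treat $P=A\otimes_kA$.

Let $V$ be the underlying $k$-module of $A$. The map of pairs $(k,V)\to(A,P)$, $v\mapsto v\otimes1$, identifies $\THH(k;V^{\otimes j})$ with $\THH(A;P^{\otimes_Aj})$ for $j=1$ and $j=p$. So we may replace $(A,P)$ by $(k,V)$. By exactness and boundedness we may assume that $V$ is a vector space, with a basis $I$.

The free $C_p$-orbits in $I^p$ do not contribute to the Tate construction. So $\varphi_V$ is the composition
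\[
\bigoplus_I\THH(k)\to\bigoplus_I\THH(k)^{tC_p}\to\Big(\bigoplus_I\THH(k)\Big)^{tC_p}.
\]
The first map is an isomorphism on $\pi_n$ for $n\ge0$ by (a). The second is an isomorphism by (\ref{double}), because $(\bigoplus_Ik)^{tC_p}=\bigoplus_Ik^{tC_p}$. \epf

\subsection{}
\noindent{\bf Proof of Theorem \ref{cartier}.} The map $\varphi$ is linear over the Frobenius of $\THH(k[t^{\pm1}])=\THH(k)[LT]$. By (c), it commutes with $T$ and intertwines $t_i$ with $t_i^p$. By Proposition \ref{segal}, its fiber has no homotopy in large degrees, and this remains true after applying $(-)^{hT}$. Using (\ref{double}), we get for $n\gg0$
\begin{equation}\label{iso}
(\pi_n\oplus\pi_{n+1})\big(\THH(A_k)^{hT}\big)\ \simeq\ \pi_n\big((\rC_k^{\,tC_p})^{hT}\big).
\end{equation}
By (a), (b) and (c), the operators $a\in k$, $t_i$, $\sigma s_i$ on the left correspond to
\[
a^p,\qquad t_i^p,\qquad c\big(s_i/u-(s_i/u)^p\big)
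\]
on the right. By Proposition \ref{const}, for $n\gg0$ the left-hand side is the product of all the graded pieces of $N_k$. This is the $(s)$-adic completion of $N_k$, with $\sigma s_i$ in the role of $s_i$. The constant $c$ may be ignored since $N_k$ is graded.

We now compute the right-hand side. The subgroup $T\times p\ZZ^m\times C_p$ of $G$ is commutative, and the action of $T\times C_p$ extends to $T\times S^1$. Hence
\[
\rH^*\big(\rC_k^{\,h(T\times C_p)}\big)=\cM_k\oplus\epsilon\cM_k
\]
as modules over $k[t^{\pm p},s,u]$. This module is finitely generated. Exhaust $BT$ by the finite complexes $(\mathbb{CP}^{r-1})^m$. Finite limits commute with inverting $u$, so
\[
(\rC_k^{\,tC_p})^{hT}=\lim_r\ \rC_k^{\,h(T\times C_p)}[u^{-1}]\big/(s_1^r,\ldots,s_m^r),
\]
where the quotients are derived. For finitely generated modules over a Noetherian ring, derived completion is ordinary completion. Thus the right-hand side of (\ref{iso}) is the completion of $M_k$ at $s=0$.

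Finally, $M_k\otimes_Z\widehat Z$ is the direct sum of the completions of $M_k$ at the points $s=a$ with $a\in\mathbb{F}_p^m$. The operators $t_i$ permute these $p^m$ summands transitively and commute with $Z$. \epf

\subsection{}
We will play Theorem \ref{cartier} against the following elementary count.

\begin{proposition}\label{mult}
Let $\fp\subset\cO_k$ be a homogeneous prime, $d=\dim\cO_k/\fp$ and $\fq=\Phi(\fp)$. Let $Q$ be a $\cD_k$-module with a good filtration, killed by a power of $\fq$. Then
\[
\ell_{Z_\fq}(Q_\fq)=p^d\cdot\ell_{(\cO_k)_\fp}\big((\gr Q)_\fp\big).
\]
\end{proposition}

\pf Both sides are additive in exact sequences with the induced filtrations, so we may assume that $\fq Q=0$. The order filtration on $Z$ comes from the grading $\deg\psi_i=p$, for which $\fq$ is homogeneous. The Rees module of $Q$ is thus a finitely generated $(Z/\fq)[u]$-module without $u$-torsion. Its localization at the prime $(u)$ is free, so $Q$ and $\gr Q$ have the same rank over $Z/\fq$.

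For homogeneous $f$, the symbol of $\Phi(f)$ is $\pm f^p$. So $Z/\fq$ acts on $\gr Q$ as the ring of $p$-th powers of $\cO_k/\fp$. The corresponding extension of fraction fields has degree $p^d$. \epf

\section{The direct image theorem}

\subsection{}
We return to the notation of Section \ref{defs}. A composition factor of a holonomic $\cD$-module is the minimal extension of a flat bundle on a smooth locally closed subvariety. We call the module {\it regular and quasi-unipotent} if all these bundles have regular singularities with rational exponents, at infinity as well as at finite distance. For $\K=\mathbb{C}$, rationality of the exponents means that the local monodromies are quasi-unipotent.

\begin{theorem}\label{main}
Let $A$ be a dg $\K[t_1,\ldots,t_m]$-algebra which is smooth over $\K$ and whose cohomology is finitely generated over $\K[t_1,\ldots,t_m]$. Then:
\begin{enumerate}
\item[i)] $\cM(A)$ has no $u$-torsion, so that $\gr M=N$;
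\item[ii)] $N$ is zero or a Cohen-Macaulay sheaf on $T^*\mathbb{A}^m$ with conic Lagrangian support;
\item[iii)] $M$ is holonomic, regular and quasi-unipotent;
\item[iv)] a dg $\K[t]$-functor between dg categories satisfying {\rm (SP)} induces a morphism of $\cD$-modules which is strict for the Hodge filtrations.
\end{enumerate}
\end{theorem}

\pf We may assume that $\K$ is algebraically closed. The assertions are local on $\mathbb{A}^m$, which is covered by translates of the torus. Translating $t_i$ translates $x_i$ and does not change the complex. The algebra $A[t^{-1}]$ again satisfies (SP).

By Proposition \ref{compare} it therefore suffices to prove the theorem for the modules $\cM_\K$, $M_\K$, $N_\K$ of Section \ref{torus}. The twist by $L$ is harmless. Indeed, for $A=\K[t]$ the module $M$ is the trivial connection \cite[Thm. 4.2]{Shk}, so iii) for $M_\K$ in this one case shows that $L$ is regular and quasi-unipotent. If $N_\K=0$ then $\cM_\K=0$, so we assume that $N_\K\ne0$.

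\subsubsection{}\label{choice}
Choose $A_\Lambda$ as in Proposition \ref{spread}. The complex $\rC_\Lambda$ has finite Tor-amplitude over $\Lambda$, and $BT$ and $BS^1$ have finite skeleta. So the homotopy fixed points we use commute with derived base change.

Generic freeness applies to finitely generated modules over $\cO_\Lambda$, over $\cD_\Lambda$ and over its Rees algebra. After localizing $\Lambda$, we may therefore assume that the following are free over $\Lambda$: the module $\cM_\Lambda$, the three graded pieces of the filtration (\ref{filt}) of $N_\Lambda$, and the finitely many nonzero modules
\[
\Ext^i_{\cO_\Lambda}(N_\Lambda,N_\Lambda),\qquad
\Ext^i_{\cO_\Lambda}(N_\Lambda,\cO_\Lambda),\qquad
\Ext^i_{\cD_\Lambda}(M_\Lambda,\cD_\Lambda).
\]
Then $\cM_\Lambda$, $M_\Lambda$, $N_\Lambda$ and these $\Ext$-modules commute with base change. We may also assume that all fibers of $N_\Lambda$ have the same dimension $d$ and the same degree $e$ with respect to the generators $t_i^{\pm1},s_i$ of $\cO_\Lambda$. Finally, invert $2$ and all primes $\le e$.

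Let $\Lambda\to k$ be any closed point. It lifts to $W(k)$ because $\Lambda$ is smooth over $\ZZ$. The hypotheses of Theorem \ref{cartier} hold by the freeness just arranged. Put $J=(\cT_\Lambda/u\cT_\Lambda)\otimes_\Lambda k$. By (\ref{filt}),
\begin{equation}\label{J}
J\subset N_k,\qquad \gr M_k\subset N_k/J .
\end{equation}

Let $\fp$ be a minimal prime of $N_k$ and $\fq=\Phi(\fp)$. These primes are homogeneous, so $\fq$ lies in the image of the flat map ${\rm Spec}\,\widehat Z\to{\rm Spec}\,Z$. Theorem \ref{cartier} therefore gives $\ell((M_k)_\fq)=p^m\ell((N_k)_\fp)$. Let $Q(\fp)\subset M_k$ be the $\fq$-power torsion. It is a $\cD_k$-submodule with $Q(\fp)_\fq=(M_k)_\fq$, and we give it the induced filtration. By Proposition \ref{mult},
\begin{equation}\label{key}
p^m\cdot\ell\big((N_k)_\fp\big)=p^{\dim\cO_k/\fp}\cdot\ell\big((\gr Q(\fp))_\fp\big).
\end{equation}

\subsubsection{}
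Take $\fp$ of the maximal dimension $d$. Then $0<\ell((N_k)_\fp)\le e<p$, and (\ref{key}) forces $d\le m$. Since $\gr M_\K$ is a subquotient of $N_\K$, the module $M_\K$ is holonomic.

\subsubsection{}\label{cm}
Holonomicity implies that $\Ext^i_{\cD_\K}(M_\K,\cD_\K)=0$ for $i\ne m$ \cite[Sect. 2.6]{HTT}. By freeness the same holds over $\Lambda$ and over $k$. The reduced trace identifies $\cD_k$ with ${\rm Hom}_Z(\cD_k,Z)$, so
\[
\Ext^i_Z(M_k,Z)=0\qquad(i\ne m).
\]
By Theorem \ref{cartier}, the $(s)$-adic completion of $\Ext^i_{\cO_k}(N_k,\cO_k)$ vanishes for $i\ne m$. This module is graded and finitely generated, so it vanishes itself. By freeness the same holds over $\K$. Thus $N_k$ and $N_\K$ are Cohen-Macaulay of pure dimension $m$, and so is the $Z$-module $M_k$.

\subsubsection{}
Now every associated prime $\fp$ of $N_k$ is minimal of dimension $m$, and (\ref{key}) gives
\begin{equation}\label{eq}
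\ell\big((N_k)_\fp\big)=\ell\big((\gr Q(\fp))_\fp\big)\le\ell\big((\gr M_k)_\fp\big).
\end{equation}
By (\ref{J}), $J_\fp=0$ for all these primes. Hence $J=0$. The $\Lambda$-module $\cT_\Lambda/u\cT_\Lambda$ is free, so it is zero, and $\cT_\Lambda=0$ because it is killed by a power of $u$. This proves i).

The support of $N_\K=\gr M_\K$ is then the characteristic variety of a holonomic module, which is conic and Lagrangian. Together with \ref{cm}, this proves ii).

\subsubsection{}
Let $Q\subset M_k$ be the sum of the $Q(\fp)$. By (\ref{eq}), $\gr(M_k/Q)$ has dimension less than $m$. Hence so does the $Z$-module $M_k/Q$. As $M_k$ has pure dimension $m$, its support in ${\rm Spec}\,Z$ equals that of $Q$. In particular, this support is conic.

Consider a composition factor of $M_\K$. On an open subset of the torus it is the direct image of a flat bundle $\mathcal V$ on a smooth closed subvariety $U$. Enlarge $\Lambda$ so that these data and a composition series are defined and flat over it, and repeat the choices of \ref{choice}.

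Let $\Sigma$ be the support of the $p$-curvature of $\mathcal V_k$ in the Frobenius twist of $T^*U_k$. It is finite over the twist of $U_k$, and all its components have dimension $\dim U$ because $\mathcal V_k$ is locally free. The support of the direct image of $\mathcal V_k$ is the preimage of $\Sigma$ under restriction of covectors to $U_k$. It has pure dimension $m$, so over our open subset it is a union of components of the support of $M_k$. Hence $\Sigma$ is conic. Being finite over the base, it lies in the zero section.

Thus $\mathcal V$ has nilpotent $p$-curvature at every closed point of $\Lambda$. By Katz's theorem \cite[Thm. 13.0]{Kz}, applied to curves in $U$, such a connection has regular singularities and rational exponents. This proves iii).

\subsubsection{}
For iv), let $\rC'\to\rC$ be the map of Hochschild complexes induced by the functor, and $\cM'\to\cM$ the resulting map of Rees modules. The functor descends to $\Lambda$ by Proposition \ref{spread}. Repeat the proof of i), replacing $\rC_\Lambda$, $X$ and $\THH(A_k)$ by the cones of the induced maps. All the properties we used pass to cones: finite generation, the vanishing of $\pi_nX$ for $n\ll0$, the natural identifications of $X/z$, $X/\sigma$ and $X_\QQ$, and the conclusion of Proposition \ref{segal}.

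So the cohomology of $\Tot({\rm Cone}(\rC'\to\rC))$ has no $u$-torsion. It contains the cokernel of $\cM'\to\cM$. The absence of $u$-torsion in this cokernel is equivalent to strictness. \epf

\subsection{}
We close with two consequences. The second is the non-commutative Barannikov-Kontsevich theorem.

\begin{corollary}\label{cor}
Let $A$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[i)] The periodic cyclic homology of $A$ over $\K$ is finite dimensional in each degree.
\item[ii)] Let $m=1$. Then $\HP_*(A,t)[\tau^{-1}]$ is free of finite rank over $\K[\tau^{\pm1}]$, and for every $n$
\[
{\rm rank}\ \HP_n(A,t)[\tau^{-1}]=\dim_\K\rH^n\big(\rC(A)(\!(\xi)\!),\ b+\xi\beta_1\big).
\]
\end{enumerate}
\end{corollary}

\pf The periodic cyclic complex is quasi-isomorphic to the Koszul complex of $\xi_1,\ldots,\xi_m$ on $\Tot(\rC)[u^{-1}]$. It therefore has a finite filtration whose spectral sequence starts from the de Rham cohomology of $M$. The latter is finite dimensional because $M$ is holonomic \cite[Sect. 3.2]{HTT}. This proves i).

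The Fourier transform of a regular holonomic module on $\mathbb{A}^1$ is a vector bundle away from $\tau=0$. Its rank is the sum of the multiplicities of the cotangent fibers in the characteristic cycle \cite[Ch. V]{Mal}. Apply this to the part of $M$ of parity $n$. Since $\gr M=N$, the sum is the dimension of the degree $n$ part of $N[\xi^{-1}]$, which is the right-hand side in ii). \epf

\end{document}
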